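\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\i{\mathrm{i}}
\def\eps{\epsilon}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\N{\mathcal{N}}
\def\P{\mathcal{P}}
\def\Tr{\mathcal{T}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{An Exact Hydrodynamic Manifold of the Nonlinear Boltzmann Equation,
Uniformly in the Knudsen Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We construct an invariant manifold of normal solutions to the hard sphere Boltzmann
equation in $\R^3$ and $\T^3$, that is, of solutions determined by their density,
velocity and temperature. In the Navier--Stokes scaling, it attracts a neighborhood
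of the Maxwellian whose size is independent of the Knudsen number $\eps$, at the
kinetic rate $e^{-ct/\eps^2}$. It yields an exact closure of the conservation laws,
and the Chapman--Enskog series is the asymptotic expansion of this closure to every
order. This solves, near equilibrium, the slow manifold problem formulated by McKean
and by Gorban and Karlin. The spectral gap condition of invariant manifold theory
fails here. We replace it by spectral analysis of the linearized equation and a
square summability property of the nonlinear term.
\end{abstract}

\tableofcontents

\section{Introduction}

The Boltzmann equation describes a dilute gas by a distribution function, whereas
fluid mechanics describes the same gas by five fields. We study the relation between
the two descriptions for
\begin{equation}\label{BE}
\partial_tF+\frac1\eps v\cdot\nabla_xF=\frac1{\eps^2}Q(F,F),
\qquad (t,x,v)\in\R^+\times\Omega\times\R^3 .
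\end{equation}
Here $\eps\in(0,1]$ is the Knudsen number, $\Omega$ is $\R^3$ or
$\T^3=(\R/2\pi\mathbb Z)^3$, and $Q$ is the symmetric bilinear operator for hard
spheres:
$$
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}|(v-u)\cdot\omega|\,
\big(F(v')F(u')-F(v)F(u)\big)\,d\omega du,
$$
with $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+((v-u)\cdot\omega)\omega$.

Hilbert \cite{H} found formal solutions that are determined by their five
hydrodynamic moments. The method of Chapman and Enskog presupposes that such
\emph{normal solutions} exist, and that other solutions approach them within a few
collision times; see Grad \cite{Gr}. McKean \cite{McK} examined this on a model
equation. Gorban and Karlin \cite{GK} formulated this part of Hilbert's sixth
problem as the existence of a slow invariant manifold, and solved it for some moment
systems. Truncating the formal series does not give an invariant manifold, and can
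give unstable equations \cite{Bo,SR}. For linear kinetic equations, the manifold is
spanned by the fluid eigenfunctions \cite{EP,KK}, and a restriction on the wave
number is in general necessary \cite{Ko}. Invariant manifolds for the steady
one-dimensional equation, where $x$ is the evolution variable, were constructed in
\cite{LY}. To our knowledge, the problem has remained open for the nonlinear
evolution \eqref{BE}.

The rigorous theory of \eqref{BE} has instead concentrated on approximation. Fluid
limits were obtained by spectral analysis in \cite{BU,GT,GL,CGT}, and expansions of
any fixed order were justified in \cite{Ca,Guo}. Recently, Li and Zhong \cite{LZ}
used spectral analysis to obtain a convergence rate and the initial layer for the
relativistic equation. All these results leave an error which is at best a power of
$\eps$. The classical construction of inertial manifolds \cite{FST} does not remove
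this error, since it needs a spectral gap larger than the Lipschitz constant of the
nonlinearity. In $\R^3$ there is no gap. In $\T^3$, the decay rates of the fluid
modes are at distance $O(1)$ from each other, while the nonlinearity has size
$\eps^{-1}$ at the frequencies $|\xi|\sim\eps^{-1}$ where one has to cut. That
construction therefore gives only a neighborhood that shrinks with $\eps$.

In this paper we construct the manifold in a neighborhood independent of $\eps$. Put
$M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=M+\eps\sqrt Mf$. Then
\begin{equation}\label{eq}
\partial_tf+\frac1\eps v\cdot\nabla_xf-\frac1{\eps^2}Lf=\frac1\eps\Gamma(f,f),
\qquad f(0)=f_0,
\end{equation}
where $\Gamma(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg)$ and $Lf=2\Gamma(\sqrt M,f)$. The
operator $L$ is self-adjoint in $L^2(\R^3_v)$, with null space
$N_0=\operatorname{span}\{1,v,|v|^2\}\sqrt M$. Let $P_0$ be the orthogonal
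projection onto $N_0$ and $P_1=I-P_0$. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the
inner product and norm of $L^2(\R^3_v)$. Let $\|g\|_\pm=\|\nu^{\pm1/2}g\|$, where
$\nu(v)\sim1+|v|$ is the collision frequency. It is classical that (cf. \cite{UY})
\begin{gather}
-(Lg,g)\sim\|P_1g\|_+^2,\label{coer}\\
P_0\Gamma(f,g)=0,\qquad
\|\Gamma(f,g)\|_-\le C\big(\|f\|_+\|g\|+\|f\|\,\|g\|_+\big).\label{Gam}
\end{gather}

The Chapman--Enskog series is the formal solution
$\Phi(U)=U+\sum_{n\ge1}\eps^nG_n(U)$, with $U=P_0U$ and $P_0G_n=0$, of the
invariance equation
\begin{equation}\label{inv}
L\Phi+\eps\Gamma(\Phi,\Phi)-\eps\Tr\Phi+\eps\,\Phi'(U)P_0\Tr\Phi=0,
\qquad \Tr=v\cdot\nabla_x .
\end{equation}
Its first term $G_1(U)=L^{-1}\big(P_1\Tr U-\Gamma(U,U)\big)$ contains the laws of
Newton and Fourier. The other terms are given in Section \ref{s5}.

\medskip
\noindent\textbf{Notations:} The letters $C,c$ stand for positive constants
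independent of $\eps$, and $a\sim b$ means $cb\le a\le Cb$. The Fourier transform in
$x$ is $\hat f(\xi)$; on $\T^3$, integrals in $\xi$ are sums. We write
$H^k=H^k_x(L^2_v)$ and $\|f\|_{H^k_\pm}=\|\nu^{\pm1/2}f\|_{H^k}$. The phase space
$X$ consists of the real functions in $H^2$. On $\T^3$ we also require
$\int P_0f\,dx=0$, which is preserved by \eqref{eq}. Solutions are taken in
$C_t(X)\cap L^2_{t,\rm loc}(H^2_+)$. Finally,
$$
\widehat{\pi_rf}(\xi)=1_{\{\eps|\xi|\le r\}}P_0\hat f(\xi).
$$
Thus $\pi_rf$ records the five hydrodynamic fields at wavelengths above a fixed
multiple of the mean free path.

\medskip
Our two results are the following.

\begin{thm}\label{thm1}
There are constants $\delta_0,c,C>0$ and $0<r_1<r_0$ such that, for each
$\eps\in(0,1]$, there is a set $\M_\eps\subset X$ containing $0$ with the following
properties.

{\rm(1)} Every datum in $\M_\eps$ generates a unique global solution of \eqref{eq},
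which stays in $\M_\eps$. We call it a normal solution. The set
$\M_\eps\setminus\{0\}$ is a $C^\infty$ submanifold of $X$. On $\T^3$ its dimension
is $\sim\eps^{-3}$ for small $\eps$.

{\rm(2)} Points of $\M_\eps$ are determined by their hydrodynamic fields:
\begin{equation}\label{det}
\|g-g'\|_{H^2}\le C\|\pi_{r_0}(g-g')\|_{H^2},\qquad g,g'\in\M_\eps .
\end{equation}
Conversely, if $U\in\pi_{r_1}X$ and $\|U\|_{H^2}\le\delta_0$, there is
$g\in\M_\eps$ with $\pi_{r_1}g=U$ and $\|g\|_{H^2}\le C\|U\|_{H^2}$.

{\rm(3)} If $f_0\in X$ and $\|f_0\|_{H^2}\le\delta_0$, then \eqref{eq} has a unique
global solution $f$. For every $T<\infty$ there is a normal solution $g$ with
\begin{equation}\label{track}
\|f(t)-g(t)\|_{H^2}\le Ce^{-ct/\eps^2}\|f_0\|_{H^2},\qquad 0\le t\le T.
\end{equation}
On $\T^3$ one can take $T=\infty$.
\end{thm}

\begin{thm}\label{thm2}
Write $\pi=\pi_{r_0}$. There is a map $\Phi_\eps:\pi X\to X$, Lipschitz uniformly in
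$\eps$, with $\pi\Phi_\eps(U)=U$ and the following properties.

{\rm(1)} The closed hydrodynamic system
\begin{equation}\label{hyd}
\partial_tU+\frac1\eps\pi\big(v\cdot\nabla_x\Phi_\eps(U)\big)=0
\end{equation}
is globally well posed in $\pi X$. The normal solutions are exactly the functions
$\Phi_\eps(U(t))$, where $U$ solves \eqref{hyd} with $U(0)\in\pi\M_\eps$.

{\rm(2)} Every solution in Theorem \ref{thm1}{\rm(3)} satisfies
\begin{equation}\label{clos}
\|f(t)-\Phi_\eps(\pi f(t))\|_{H^2}\le Ce^{-ct/\eps^2}\|f_0\|_{H^2},\qquad t\ge0 .
\end{equation}

{\rm(3)} Let $N\ge1$, $U=P_0U\in X\cap H^{4N+4}$ and $\|U\|_{H^2}\le\delta_0$. Then
\begin{equation}\label{CE}
\Big\|\Phi_\eps(\pi U)-U-\sum_{n=1}^N\eps^nG_n(U)\Big\|_{H^2}\le C_{N,U}\,\eps^{N+1},
\end{equation}
where $C_{N,U}$ depends only on $N$ and $\|U\|_{H^{4N+4}}$.
\end{thm}

\begin{remark}
The order $\eps^{-2}$ of the exponent in \eqref{clos} is optimal. On $\T^3$, take
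$f_0=P_1f_0$ independent of $x$, so that $\pi f(t)=0$. Letting $f_0\to0$ along a ray
in \eqref{clos} gives $\|e^{sL}P_1\|\le Ce^{-cs}$. Hence $c$ cannot exceed the
spectral gap of $L$, for any closure that vanishes at $0$.
\end{remark}

\begin{remark}
The theorems concern Reynolds numbers that are small but independent of $\eps$. They
apply to a larger solution from the time it enters the ball of radius $\delta_0$. We
do not claim that $\M_\eps$ is unique or smooth at $0$, or that normal solutions
satisfy $F\ge0$. The fields can be prescribed freely for $\eps|\xi|\le r_1$, while
those with $\eps|\xi|\le r_0$ are used to identify a normal solution.
\end{remark}

\begin{remark}
The proof uses only \eqref{coer}, \eqref{Gam}, Lemma \ref{spec} and the recursion in
Section \ref{s5}. These are available for the relativistic hard ball model at a
fixed speed of light, where $\nu\sim1$; see \cite[Sections 2 and 5]{LZ}. Both
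theorems therefore hold for that model too.
\end{remark}

We now explain the proof. We start from the method of \cite{BU} in the form used in
\cite{LZ}. The linear semigroup splits into fluid eigenmodes and an exponentially
damped remainder. On a microscopic source the eigenmodes gain a factor $\eps|\xi|$,
which cancels the factor $\eps^{-1}$ in Duhamel's formula. In \cite{LZ} the
eigenvalues are then replaced by their Taylor polynomials. We keep them exact, and
use the splitting to define an inner product in which the fluid part of the
semigroup is normal.

After a cut-off of the nonlinearity, let $\Psi$ be the flow over one collision time
$\eps^2$, and let $A$ be its linear part. Duhamel's formula shows that along every
orbit
\begin{equation}\label{idea}
\sum_{n\ge0}\|\Psi'(\Psi^nf)-A\|^2\ \text{ is small, uniformly in }\eps .
\end{equation}
The sum of the first powers has no such bound. However, one step raises the
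Dirichlet quotient of a vector only by the \emph{square} of the perturbation (Lemma
\ref{quot}), so \eqref{idea} suffices. It follows that the images under $\Psi^m$ of
the slow linear subspace have slow chords. The same lemma, applied to the adjoints,
shows that their normal vectors are fast. A variational argument turns these two
facts into exponential attraction, and the images converge to the desired manifold.

Dirichlet quotients go back to Agmon and Nirenberg \cite{AN}, and were used for
invariant sets of the Navier--Stokes equations in \cite{FS,CFKM}. Transporting a
linear subspace by the flow is Hadamard's method; see \cite{CFNT}. The integral term
in \eqref{ip} below is a device from \cite{GMM}.

Section \ref{s2} contains the spectral analysis. Section \ref{s3} proves
\eqref{idea}, and Section \ref{s4} proves the two theorems. The auxiliary facts are
collected in Section \ref{s5}.

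\section{Spectral analysis}\label{s2}

Let $B_\eps=L-\eps v\cdot\nabla_x$ and $S(t)=e^{tB_\eps/\eps^2}$. The symbol of
$B_\eps$ is $B(\eps\xi)$, where $B(\zeta)=L-\i v\cdot\zeta$. We use the following
known result; the weighted bound \eqref{proj} is in \cite[Theorem 1.6]{GL} and
\cite[Section 2]{CGT}.

\begin{lem}[\cite{EP,UY,GL}]\label{spec}
The operator $B(\zeta)$ generates a contraction semigroup on $L^2(\R^3_v)$, and
$B(\zeta)^*=B(-\zeta)$. For every sufficiently small $r_0>0$ the following hold.

{\rm(1)} For $0<|\zeta|\le r_0$ there are finite rank projections $\P_j(\zeta)$,
$j=-1,0,1,2$, commuting with $B(\zeta)$, such that $\P_j\P_k=\delta_{jk}\P_j$ and
$$
B(\zeta)\P_j=\lambda_j\P_j,\qquad
\lambda_j=-\i\mu_j|\zeta|-\kappa_j|\zeta|^2+O(|\zeta|^3),\qquad
\mu_j\in\R,\ \kappa_j>0 .
$$
There are mutually orthogonal projections $\P_j^0(\zeta/|\zeta|)$ with sum $P_0$
such that
\begin{equation}\label{proj}
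\|(\P_j-\P_j^0)g\|_+\le C|\zeta|\,\|g\|_- .
\end{equation}

{\rm(2)} For $|\zeta|>r_0$ we have $\|e^{tB(\zeta)}\|\le Ce^{-\tau t}$, where
$C,\tau>0$ depend on $r_0$.
\end{lem}

The indices $\pm1$, $0$ and $2$ label the sound modes, the heat mode and the double
shear mode. Complex conjugation together with $\zeta\mapsto-\zeta$ exchanges the two
sound modes and preserves the others. For this reason, the operators on $X$ defined
below map real functions to real functions.

Fix $r_0$ so small that, for $0<|\zeta|\le r_0$, we have
$-\Re\lambda_j\sim|\zeta|^2$, $-\Re\lambda_j\le\frac14$ and
$\|P_0-\sum_j\P_j\|\le\frac12$. For these $\zeta$, put
$$
g^j=\P_jg,\qquad g^\flat=\sum_jg^j,\qquad g^\sharp=g-g^\flat .
$$
Since $\sum_j\P_j$ annihilates $g^\sharp$ and fixes $g^\flat$,
\begin{equation}\label{split}
\|P_0g^\sharp\|\le\min\{\tfrac12,C|\zeta|\}\|g^\sharp\|,\qquad
\|P_0g^\flat\|\ge\tfrac12\|g^\flat\| .
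\end{equation}
For $|\zeta|>r_0$, put $g^j=0$ and $g^\sharp=g$. We do the same for $\zeta=0$, which
matters only on $\T^3$, where then $P_0g=0$. Define
\begin{equation}\label{ip}
\la g,h\ra_\zeta=\sum_j(g^j,h^j)+(g^\sharp,h^\sharp)
+1_{\{|\zeta|>r_0\}}\int_0^\infty\big(P_0e^{sB(\zeta)}g,P_0e^{sB(\zeta)}h\big)ds .
\end{equation}
Differentiating along the semigroup shows that
$d_\zeta(g):=-\Re\la B(\zeta)g,g\ra_\zeta$ is given by
\begin{equation}\label{dz}
d_\zeta(g)=-\sum_j\Re\lambda_j\|g^j\|^2-(Lg^\sharp,g^\sharp)
+\tfrac12 1_{\{|\zeta|>r_0\}}\|P_0g\|^2 .
\end{equation}
For $f,h\in X$ we set
$$
\la f,h\ra=\Re\int(1+|\xi|^2)^2\la\hat f,\hat h\ra_{\eps\xi}\,d\xi,\qquad
\D(f)=\frac1{\eps^2}\int(1+|\xi|^2)^2d_{\eps\xi}(\hat f)\,d\xi,
$$
and $|f|=\la f,f\ra^{1/2}$. From now on, orthogonality, adjoints and distances in
$X$ refer to this inner product. The decomposition $f=f^\flat+f^\sharp$ gives an
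orthogonal splitting $X=X^\flat\oplus X^\sharp$, which is invariant under $S(t)$.

\begin{lem}\label{norm}
We have $|f|\sim\|f\|_{H^2}$, $\frac d{dt}|S(t)f|^2=-2\D(S(t)f)$ and
\begin{equation}\label{Dsim}
\D(f)\sim\|\nabla_xf^\flat\|_{H^2}^2+\eps^{-2}\|f^\sharp\|_{H^2_+}^2 .
\end{equation}
If $P_0y=0$, then
\begin{equation}\label{gain}
\eps^{-1}|\la y,f\ra|\le C\|y\|_{H^2_-}\D(f)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The norms are equivalent by Lemma \ref{spec}, and the identity follows from the
definition of $d_\zeta$. By \eqref{coer}, \eqref{split} and \eqref{dz},
$$d_\zeta(g)\sim|\zeta|^2\|g^\flat\|^2+\|g^\sharp\|_+^2,$$
which gives \eqref{Dsim}.

For \eqref{gain}, it suffices to show
$|\la y,g\ra_\zeta|\le C\|y\|_-d_\zeta(g)^{1/2}$. Let $|\zeta|\le r_0$. Since
$\P^0_jy=0$, \eqref{proj} gives $\|y^j\|_+\le C|\zeta|\|y\|_-$ and
$\|y^\sharp\|_-\le C\|y\|_-$, and the bound follows. Let $|\zeta|>r_0$. For a unit
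vector $e\in N_0$,
$$
\int_0^\infty|(e^{sB(\zeta)}y,e)|^2ds
\le C\|y\|_-^2\int_0^\infty d_{-\zeta}(e^{sB(-\zeta)}e)\,ds\le C\|y\|_-^2 .
$$
The Cauchy--Schwarz inequality in \eqref{ip} now gives the bound in this case.
\end{proof}

Let $A=S(\eps^2)$. By Lemma \ref{norm}, there is $d_0\in(0,\frac12]$, independent of
$\eps$, such that $|Af|^2\le(1-d_0)|f|^2$ on $X^\sharp$. Let $D$ be the operator
that multiplies $\hat f^j(\xi)$ by $1-e^{2\Re\lambda_j(\eps|\xi|)}$ and $f^\sharp$
by $d_0$. It is self-adjoint and injective, it commutes with $S(t)$, and
$0\le D\le\frac12$. Moreover,
\begin{gather}
A^*A\le I-D,\quad AA^*\le I-D,\quad\text{with equality on }X^\flat,\label{AD}\\
\la Df,f\ra\sim\eps^2\|\nabla_xf^\flat\|_{H^2}^2+\|f^\sharp\|_{H^2}^2 .\label{Dq}
\end{gather}
For $h\ne0$, the \emph{Dirichlet quotient} is $q(h)=\la Dh,h\ra/|h|^2$. The next
lemma takes the place of the spectral gap.

\begin{lem}\label{quot}
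Let $\tilde A$ be $A$ or $A^*$. Suppose that a finite or infinite sequence in $X$
satisfies $h_0\ne0$, $q(h_0)\le d_0/4$ and
$$
|h_{n+1}-\tilde Ah_n|\le\gamma_n|h_n|,\qquad 24\sum_n\gamma_n^2\le d_0/4 .
$$
Then $|h_{n+1}|\ge\frac14|h_n|$ and $q(h_n)\le q(h_0)+24\sum_{k<n}\gamma_k^2$.
\end{lem}

\begin{proof}
By induction it is enough to treat one step. Let $|h|=1$, $q=q(h)\le d_0/2$, and
$h'=\tilde Ah+e$ with $|e|\le\gamma\le\frac14$. Since
$|h^\sharp|^2\le q/d_0\le\frac12$, \eqref{AD} gives
$|\tilde Ah|^2\ge\frac12|h^\flat|^2\ge\frac14$. Thus $|h'|\ge\frac14$.

Put $Z=D-q$, so that $\la Zh,h\ra=0$ and $\|Z\|\le\frac12$. The operator $Z$
commutes with $\tilde A$, and it is a positive constant on $X^\sharp$. Using the
equality in \eqref{AD} on $X^\flat$ and the inequality on $X^\sharp$, we find
$$
\la Z\tilde Ah,\tilde Ah\ra\le\la Z(I-D)h,h\ra=(1-q)\la Zh,h\ra-|Zh|^2=-|Zh|^2 .
$$
Also $|Z\tilde Ah|\le|Zh|$. Therefore
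$$
(q(h')-q)|h'|^2=\la Zh',h'\ra\le-|Zh|^2+2\gamma|Zh|+\tfrac12\gamma^2
\le\tfrac32\gamma^2,
$$
and $q(h')\le q+24\gamma^2$.
\end{proof}

\section{Linear approximation of the nonlinear flow}\label{s3}

\subsection{Global existence for a truncated equation}

For an interval $I$ with left endpoint $t_0$, let $Y(I)$ be the space of
$h\in C(I;X)$ for which
$$\|h\|_{Y(I)}=\sup_I|h|+\Big(\int_I\D(h)dt\Big)^{1/2}<\infty .$$
Suppose that $\partial_th=\eps^{-2}B_\eps h+\eps^{-1}y+z$ with $P_0y=0$. By Lemma
\ref{norm},
\begin{equation}\label{en}
\tfrac12\tfrac d{dt}|h|^2+\D(h)\le C\|y\|_{H^2_-}\D(h)^{1/2}+|z||h|,
\end{equation}
and hence
\begin{equation}\label{lin}
\|h\|_{Y(I)}\le C\big(|h(t_0)|+\|y\|_{L^2(I;H^2_-)}+\|z\|_{L^1(I;X)}\big).
\end{equation}
These bounds hold first for regular data and sources. By density, they extend to,
and define, the solution whenever the right side of \eqref{lin} is finite.

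Put $b(f)=\|\nabla_xf^\flat\|_{H^1}+\|f^\sharp\|_{H^2}$. Then
$b(f)\le C\min\{|f|,\D(f)^{1/2}\}$.

\begin{lem}\label{bil}
We have
$\|\Gamma(f,h)\|_{H^2_-}\le C\big(\D(f)^{1/2}|h|+\eps\,b(f)\D(h)^{1/2}\big)$. In
particular, $\|\Gamma(f,f)\|_{H^2_-}\le C|f|\D(f)^{1/2}$.
\end{lem}

\begin{proof}
Let $[f]=\|f\|_{L^\infty_xL^2_v}+\|\nabla_xf\|_{H^1}$. By \eqref{Gam}, Leibniz' rule
and the embeddings $H^2_x\subset L^\infty_x$ and $H^1_x\subset L^4_x$,
$$
\|\Gamma(f,h)\|_{H^2_-}\le C\big([\nu^{1/2}f]\,\|h\|_{H^2}+[f]\,\|h\|_{H^2_+}\big).
$$
In three dimensions $\|f^\flat\|_{L^\infty_xL^2_v}\le C\|\nabla_xf^\flat\|_{H^1}$;
on $\T^3$, note that $f^\flat$ has no zero mode. By \eqref{proj}, the weight
$\nu^{1/2}$ is bounded on $X^\flat$. Hence $[f]\le Cb(f)$,
$[\nu^{1/2}f]\le C\D(f)^{1/2}$ and $\|h\|_{H^2_+}\le C(|h|+\eps\D(h)^{1/2})$.
Inserting these bounds gives the lemma.
\end{proof}

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on
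$[1,\infty)$. For a small constant $R>0$, we consider
\begin{equation}\label{cut}
\partial_tf=\eps^{-2}B_\eps f+\eps^{-1}\N(f),\qquad
\N(f)=\chi(|f|^2/R^2)\,\Gamma(f,f).
\end{equation}
This is \eqref{eq} when $|f|\le R/2$, and it is linear when $|f|\ge R$. Put
$$
a_f=1_{\{|f|\le R\}}\D(f)^{1/2},\qquad b_f=1_{\{|f|\le R\}}b(f),\qquad
\gamma_I(f)^2=\int_Ia_f^2\,dt+\eps^2\sup_Ib_f^2 .
$$
At a time when $|f|\le|g|$, we write $h=f-g$ and
\begin{align*}
\N(f)-\N(g)={}&\big(\chi(|f|^2/R^2)-\chi(|g|^2/R^2)\big)\Gamma(f,f)\\
&+\chi(|g|^2/R^2)\,\Gamma(f+g,h).
\end{align*}
The first term vanishes unless $|f|\le R$, and its scalar factor is at most
$C|h|/R$. The second term vanishes unless both $|f|,|g|\le R$. Lemma \ref{bil} and
symmetry in $f,g$ therefore give
$$
\|\N(f)-\N(g)\|_{H^2_-}\le C(a_f+a_g)|h|+C\eps(b_f+b_g)\D(h)^{1/2},
$$
and so
\begin{equation}\label{lip}
\|\N(f)-\N(g)\|_{L^2(I;H^2_-)}\le C\big(\gamma_I(f)+\gamma_I(g)\big)\|f-g\|_{Y(I)} .
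\end{equation}
In the same way, $\|\N'(f)h\|_{L^2(I;H^2_-)}\le C\gamma_I(f)\|h\|_{Y(I)}$.

\begin{lem}\label{flow}
If $R$ is small, independently of $\eps$, then \eqref{cut} generates a semigroup of
$C^\infty$ maps $\Psi_t:X\to X$. Along each orbit
$\frac d{dt}|f|^2+\D(f)\le0$, and for all $t\ge0$,
\begin{gather}
|\Psi_tf_0-\Psi_tg_0|\le C|f_0-g_0|,\label{stab}\\
|\Psi_tf_0-S(t)f_0|\le CR\min\{|f_0|,R\}.\label{near}
\end{gather}
\end{lem}

\begin{proof}
Let $|f_0|<2R$. Since $\gamma_I(f)\le C\|f\|_{Y(I)}$, \eqref{lin} and \eqref{lip}
show that the Duhamel map is a contraction on a ball of radius $CR$ in
$Y([0,\infty))$. The map $\N$ is smooth from $Y(I)$ to $L^2(I;H^2_-)$, so the
solution is smooth in $f_0$ by the implicit function theorem. A larger datum evolves
linearly as long as $|f|\ge R$. Restarting at a time when $R<|f|<2R$, if there is
one, gives existence and smoothness for all data.

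We have $\|\N(f)\|_{H^2_-}\le C\min\{|f|,R\}a_f$. With \eqref{en}, this gives the
energy inequality for any solution. Hence $|f|$ is nonincreasing and
\begin{equation}\label{aint}
\int_0^\infty a_f^2\,dt\le R^2,\qquad \gamma_I(f)\le CR .
\end{equation}
Applying \eqref{lin} and \eqref{lip} to the difference of two solutions, we obtain
\begin{equation}\label{diff}
\|f-g\|_{Y(I)}\le C|f(t_0)-g(t_0)| .
\end{equation}
This proves uniqueness and \eqref{stab}. Finally, \eqref{near} follows from
\eqref{lin} applied to $f-S(t)f_0$, together with \eqref{aint}.
\end{proof}

A solution of \eqref{eq} with $|f_0|<R/2$ satisfies the same energy inequality, so
it stays in this ball and coincides with $\Psi_tf_0$.

\subsection{Approximation over one collision time}

Let $\Psi=\Psi_{\eps^2}$.

\begin{lem}\label{step}
There is a function $\gamma:X\to[0,\infty)$ such that, for all $f_0,g_0\in X$,
\begin{gather}
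|\Psi f_0-\Psi g_0-A(f_0-g_0)|\le\big(\gamma(f_0)+\gamma(g_0)\big)|f_0-g_0|,
\label{st1}\\
\|\Psi'(f_0)-A\|\le\gamma(f_0),\qquad
\sum_{n\ge0}\gamma(\Psi^nf_0)^2\le CR^2 .\label{st2}
\end{gather}
\end{lem}

\begin{proof}
Let $f(t)=\Psi_tf_0$, $I_n=[n\eps^2,(n+1)\eps^2]$ and
$\gamma(f_0)=C\gamma_{I_0}(f)$. Estimate \eqref{st1} follows from \eqref{lin},
applied to $f-g-S(t)(f_0-g_0)$, together with \eqref{lip} and \eqref{diff}. The same
argument for the linearized equation gives the first bound in \eqref{st2}.

By \eqref{aint}, the second bound follows once we prove
\begin{equation}\label{bsup}
\eps^2\sup_{I_n}b_f^2\le C\int_{I_n\cup I_{n+1}}a_f^2\,dt .
\end{equation}
Let $t\in I_n$ with $|f(t)|\le R$. By \eqref{Dq}, \eqref{AD} and Lemma \ref{norm},
$$
\eps^2b(f(t))^2\le C\big(|f(t)|^2-|Af(t)|^2\big)
=2C\int_0^{\eps^2}\D(S(s)f(t))\,ds .
$$
By \eqref{lin},
$$
\int_0^{\eps^2}\D\big(f(t+s)-S(s)f(t)\big)ds\le CR^2\int_t^{t+\eps^2}a_f^2\,ds .
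$$
Since $\D^{1/2}$ is a seminorm and $\D(f)=a_f^2$ after time $t$, these two
inequalities imply \eqref{bsup}.
\end{proof}

\section{Hydrodynamic manifold and rate of attraction}\label{s4}

We first fix the remaining constants. If $q(h)\le2\eta$, then
$|h^\sharp|^2\le2\eta|h|^2/d_0$. By \eqref{split},
$\|\pi h\|_{H^2}\ge\frac12\|h^\flat\|_{H^2}-\|h^\sharp\|_{H^2}$. We can therefore
fix $\eta\in(0,d_0/8]$, independent of $\eps$, such that
\begin{equation}\label{mom}
\la Dh,h\ra\le2\eta|h|^2\quad\Longrightarrow\quad|h|\le C|\pi h| .
\end{equation}
Next we fix $R$ so small that $CR\le\frac12$ in \eqref{near} and that, for all
$f,g\in X$,
\begin{equation}\label{Rsm}
\gamma(f)\le\frac\eta{128},\qquad
24\sum_{n\ge0}\big(\gamma(\Psi^nf)+\gamma(\Psi^ng)\big)^2\le\frac\eta{64}.
\end{equation}
Lemma \ref{quot} then applies to differences of orbits, to products of the
derivatives $\Psi'$ along an orbit, and to their adjoints. In each case, a quotient
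that starts at or below $2\eta$ increases by at most $\eta/64$ in total, and the
vector never vanishes. We refer to this as the \emph{quotient bound}. We set
$\theta=\sqrt{\eta/32}$ and $\sigma=1-\eta/128$.

\subsection{Approximate manifolds}

Let $\Sigma$ and $\Sigma_1$ be the spectral subspaces of $D$ for the intervals
$[0,\eta]$ and $[0,\eta/16]$. They lie in $X^\flat$, and $S(t)\Sigma=\Sigma$. Define
$$\M_m=\Psi^m\Sigma,\qquad m\ge0 .$$
By the quotient bound and Lemma \ref{quot},
\begin{equation}\label{cone}
\la D(g-g'),g-g'\ra\le2\eta|g-g'|^2,\qquad g,g'\in\M_m,
\end{equation}
and $|\Psi^mU-\Psi^mU'|\ge4^{-m}|U-U'|$ on $\Sigma$. Thus $\M_m$ is a closed smooth
submanifold. Its tangent space at $\Psi^mU$ is the closed subspace
$E=(\Psi^m)'(U)\Sigma$. We write $P_V$ for the orthogonal projection onto a closed
subspace $V$.

\begin{lem}\label{trans}
Let $E$ be a tangent space of some $\M_m$.

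{\rm(1)} If $q(p)\le\eta/8$, then $|P_Ep|\ge\theta|p|$.

{\rm(2)} Let $f\in X$, $K\ge0$, $J_n=(\Psi^n)'(f)$ and
$W=\{w\in X:J_Kw\perp\Sigma_1\}$. Then
\begin{gather}
|J_nw|\le\sigma^n|w|,\qquad w\in W,\quad 0\le n\le K,\label{Wdec}\\
|P_Eh|+2|P_Wh|\ge\theta|h|,\qquad h\in X.\label{span}
\end{gather}
\end{lem}

\begin{proof}
(1) Suppose that $p\neq0$ and $q(p)\le\eta/2$. By the quotient bound for adjoints,
$p_0=(\Psi^m)'(U)^*p$ is nonzero and $q(p_0)<\eta$. Hence $p_0\notin\Sigma^\perp$,
which means that $p\notin E^\perp$. It follows that
$|D^{1/2}p|\ge\sqrt{\eta/2}\,|p|$ for all $p\in E^\perp$.

Now let $q(p)\le\eta/8$, and apply this inequality to $p-P_Ep$. We get
$$
\sqrt{\eta/2}\,\big(|p|-|P_Ep|\big)\le|D^{1/2}(p-P_Ep)|
\le\sqrt{\eta/8}\,|p|+|P_Ep| .
$$
Hence $\sqrt{\eta/8}\,|p|\le2|P_Ep|$, as claimed.

(2) Let $w\in W$ and $n\le K$. If $J_nw\ne0$ and $q(J_nw)\le\eta/32$, the quotient
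bound gives $J_Kw\ne0$ and $q(J_Kw)<\eta/16$. This contradicts $J_Kw\perp\Sigma_1$.
So $J_nw=0$ or $q(J_nw)>\eta/32$. By \eqref{AD}, \eqref{st2} and \eqref{Rsm},
$$
|J_{n+1}w|\le\Big(\sqrt{1-\eta/32}+\frac\eta{128}\Big)|J_nw|\le\sigma|J_nw|,
$$
which proves \eqref{Wdec}.

The space $W^\perp$ is the closure of $J_K^*\Sigma_1$. By the quotient bound for
adjoints, $q\le\eta/8$ on $W^\perp\setminus\{0\}$. Applying (1) to $h-P_Wh$, we
obtain $|P_Eh|\ge\theta(|h|-|P_Wh|)-|P_Wh|$. This implies \eqref{span}.
\end{proof}

\begin{lem}\label{shadow}
There is $r_1\in(0,r_0)$, independent of $\eps$, such that the following hold for
all $m\ge0$ and $g_0\in\M_m$.

{\rm(1)} For every $f_0\in X$ and $K\ge0$ there is $g\in\M_m$ with
$$
|\Psi^nf_0-\Psi^ng|\le\frac4\theta\,\sigma^n|f_0-g_0|,\qquad 0\le n\le K .
$$

{\rm(2)} For every $U\in\pi_{r_1}X$ there is $g\in\M_m$ with $\pi_{r_1}g=U$ and
$$|g-g_0|\le\frac2\theta|\pi_{r_1}g_0-U| .$$
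\end{lem}

\begin{proof}
(1) Let $\rho(f,f')=\max_{0\le n\le K}\sigma^{-n}|\Psi^nf-\Psi^nf'|$. By
\eqref{stab}, this metric is equivalent to the norm. Thus $X\times\M_m$ is complete
for the metric $\rho(f,f')+|g-g'|$. Apply Ekeland's principle (Lemma \ref{Ek}) to
$\phi(f,g)=|f-g|$, with parameter $\theta/4$ and starting point $(f_0,g_0)$. We
obtain a point $(f,g)$ such that $\rho(f_0,f)\le\frac4\theta|f_0-g_0|$ and
$$
|f'-g'|\ge|f-g|-\frac\theta4\big(\rho(f,f')+|g-g'|\big),\qquad
(f',g')\in X\times\M_m .
$$
We claim that $h=f-g$ is zero. Suppose not. Let $E$ be the tangent space at $g$, and
let $W$ be the space of Lemma \ref{trans}(2) for $f$ and $K$. Moving $g'$ along
smooth curves through $g$, with $f'=f$, gives $|P_Eh|\le\frac\theta4|h|$. For
$w\in W$, \eqref{Wdec} gives $\rho(f,f+sw)=|s||w|+o(s)$. Taking $f'=f+sw$ and $g'=g$
therefore gives $|P_Wh|\le\frac\theta4|h|$. These two bounds contradict
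\eqref{span}. Hence $f=g$, and the bound on $\rho(f_0,f)$ is the assertion.

(2) Let $V\in\pi_{r_1}X$ be nonzero, and put $p=\pi_{r_1}^*V$. Since
$\la p,V\ra=|V|^2$, we have $|p|\ge|V|$. The Fourier transform of $p$ is supported
in $\eps|\xi|\le r_1$. By \eqref{split},
$$|p^\sharp|^2=\la V,\pi_{r_1}p^\sharp\ra\le Cr_1|V||p^\sharp| .$$
Hence \eqref{Dq} gives $q(p)\le Cr_1^2\le\eta/8$, if $r_1$ is small. By Lemma
\ref{trans}(1), $|P_Ep|\ge\theta|V|$ for every tangent space $E$.

Now apply Lemma \ref{Ek} on $\M_m$ to $\phi(g)=|\pi_{r_1}g-U|$, with parameter
$\theta/2$ and starting point $g_0$. The resulting point $g$ satisfies the stated
distance bound. If $V=\pi_{r_1}g-U$ were nonzero, differentiation along $\M_m$ would
give $|P_E\pi_{r_1}^*V|\le\frac\theta2|V|$, which is impossible.
\end{proof}

\subsection{The invariant manifold}

\begin{lem}\label{limit}
The sets $\M_m$ converge in Hausdorff distance to a closed set $\M$, which contains
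$0$ and satisfies \eqref{cone}. We have $\Psi_t\M\subset\M$ for $t\ge0$, and $\Psi$
is a bi-Lipschitz map of $\M$ onto itself. The set $\M\setminus\{0\}$ is a
$C^\infty$ submanifold modelled on $\Sigma$.
\end{lem}

\begin{proof}
Lemma \ref{shadow}(1) implies
\begin{equation}\label{contr}
\dist(\Psi^Kf,\M_{m+K})\le C\sigma^K\dist(f,\M_m).
\end{equation}
By \eqref{near} and $A\Sigma=\Sigma$, the Hausdorff distance between $\M_0$ and
$\M_1$ is at most $CR^2$. Apply \eqref{contr} with $m=0$ and $f\in\M_1$, and then
with $m=1$ and $f\in\M_0$. This shows that the Hausdorff distance between $\M_K$ and
$\M_{K+1}$ is at most $C\sigma^K$. Hence the closed limit $\M$ exists. It contains
$0$, and \eqref{cone} passes to the limit.

For $U\in\Sigma$, \eqref{near} gives $\dist(\Psi_tU,\Sigma)\le CR^2$. Since $\Psi_t$
commutes with $\Psi$, \eqref{contr} shows that every point of $\Psi_t\M_K$ lies
within $C\sigma^K$ of $\M_K$. Letting $K\to\infty$ and using \eqref{stab}, we obtain
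$\Psi_t\M\subset\M$. By \eqref{cone} and Lemma \ref{quot},
$|\Psi g-\Psi g'|\ge\frac14|g-g'|$ on $\M$, so $\Psi\M$ is closed. It is dense in
$\M$, because $\Psi\M_K=\M_{K+1}$. Thus $\Psi\M=\M$.

The norm is nonincreasing along orbits, and the flow is linear for $|f|\ge R$.
Consequently every $\M_m$, and hence $\M$, coincides with $\Sigma$ in the region
$\{|f|>R\}$.

Let $g\in\M$ have backward orbit $g_{-n}\in\M$, and suppose that
$s=\sup_{n\ge0}|g_{-n}|\le R$. By \eqref{near},
$|g_{-k}-A^ng_{-k-n}|\le s/2$. Since $D$ is injective,
$$|(A^*)^nh|^2\le\la(I-D)^nh,h\ra\to0\qquad\text{for each }h\in X .$$
Thus $A^ng_{-k-n}\rightharpoonup0$ as $n\to\infty$. We conclude that $|g_{-k}|\le s/2$
for all $k$, so that $s=0$.

Therefore, if $g\ne0$, there is $n$ with $|g_{-n}|>R$. Since $\Psi^n$ is a
homeomorphism of $\M$, a neighborhood of $g$ in $\M$ is the image of an open subset
of $\Sigma$ under the smooth embedding $\Psi^n|_\Sigma$. This proves the last
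assertion.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
Define $\M_\eps=\{g\in\M:|g|<R/2\}$. Part (1) follows from Lemmas \ref{flow} and
\ref{limit}. On $\T^3$, the space $\Sigma$ contains all fluid modes with
$0<\eps|\xi|\le c$ and none with $\eps|\xi|>r_0$. Hence $\dim\Sigma\sim\eps^{-3}$ for
small $\eps$.

Estimate \eqref{det} holds on all of $\M$, by \eqref{cone} and \eqref{mom}. To prove
the converse statement in (2), let $g_k\in\M$ and $e_k=|\pi_{r_1}g_k-U|>0$.
Approximate $g_k$ by a point of $\M_m$ with $m$ large, apply Lemma \ref{shadow}(2),
and approximate the result by a point of $\M$. This gives $g_{k+1}\in\M$ with
$$e_{k+1}\le e_k/2,\qquad |g_{k+1}-g_k|\le\frac3\theta e_k .$$
Start from $g_0=0$, and stop if some $e_k$ vanishes. The sequence converges to a
point $g\in\M$ with $\pi_{r_1}g=U$ and $|g|\le\frac6\theta|U|$. If $\delta_0$ is
small, then $g\in\M_\eps$.

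For (3), let $f_0\in X$ and $d=\dist(f_0,\M)$. If $d=0$, take $g=f$. Otherwise,
choose $K\ge T/\eps^2$, and then $m$ such that the Hausdorff distance between $\M_m$
and $\M$ is less than $\sigma^Kd$. Apply Lemma \ref{shadow}(1), and replace the
resulting point by a point $\bar g\in\M$ within distance $\sigma^Kd$ of it. By
\eqref{stab},
\begin{equation}\label{att}
|\Psi_tf_0-\Psi_t\bar g|\le Ce^{-ct/\eps^2}\dist(f_0,\M),\qquad 0\le t\le T,
\end{equation}
where $c=-\ln\sigma$ and $C$ does not depend on $T$. Since $0\in\M$, we have
$d\le|f_0|$, and hence $|\bar g|\le C|f_0|$. For small $\delta_0$, both orbits stay
in $\{|f|<R/2\}$ and solve \eqref{eq}. This proves \eqref{track}.

On $\T^3$, the space $\pi X$ has finite dimension. By \eqref{det}, closed bounded
subsets of $\M$ are then compact. We may therefore let $T\to\infty$ along a
subsequence for which $\bar g$ converges. \qed

\subsection{Exact closure and Chapman--Enskog expansion}

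\noindent\textbf{Proof of Theorem \ref{thm2}.}
By \eqref{cone} and \eqref{mom}, the rule $\pi g\mapsto g-\pi g$ defines a Lipschitz
map from $\pi\M$ to $\ker\pi$. By Kirszbraun's theorem, it extends with the same
Lipschitz constant to a map $\varphi:\pi X\to\ker\pi$. Put
$\Phi_\eps(U)=U+\varphi(U)$. Then $\pi\Phi_\eps(U)=U$, and $\Phi_\eps(\pi g)=g$ on
$\M$. Consequently,
\begin{equation}\label{Phid}
|f-\Phi_\eps(\pi f)|\le C\dist(f,\M),\qquad f\in X .
\end{equation}

The operator $\pi\Tr$ is bounded on $X$. Hence \eqref{hyd} is an ordinary
differential equation with a globally Lipschitz vector field. Applying $\pi$ to
\eqref{eq} shows that $\pi g$ solves \eqref{hyd} whenever $g$ is a normal solution.
Uniqueness for \eqref{hyd} now gives (1). By \eqref{att} and the invariance of $\M$,
\begin{equation}\label{att2}
\dist(\Psi_tf,\M)\le Ce^{-ct/\eps^2}\dist(f,\M),\qquad f\in X,\quad t\ge0 .
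\end{equation}
Together with \eqref{Phid}, this gives (2).

It remains to prove (3). We denote the given field by $U_0$, and put $k=4N+4$ and
$\Phi^N(U)=U+\sum_{n=1}^N\eps^nG_n(U)$. Constants marked $C'$ may depend on $N$ and
$\|U_0\|_{H^k}$. We may assume that $\eps$ is small in terms of these quantities,
since otherwise \eqref{CE} follows by enlarging the constant. As
$\pi\Phi^N(U_0)=\pi U_0$, it suffices by \eqref{Phid} to prove
\begin{equation}\label{goal}
\dist(\Phi^N(U_0),\M)\le C'\eps^{N+1}.
\end{equation}
We do so by giving $\Phi^N(U_0)$ an approximate past that lasts many collision
times.

Let $\Lambda$ be the Fourier projection onto $|\xi|\le\eps^{-1/2}$. Consider, for
$U=\Lambda P_0U\in X$, the equation
$$
\partial_tU=-\eps^{-1}\Lambda P_0\Tr\Phi^N(U),\qquad U(0)=\Lambda U_0 .
$$
By Lemma \ref{coef}, $\|G_n(U)\|_{H^k}\le C'\eps^{-n/2}$ when $U=\Lambda U$ stays in
a bounded subset of $H^k$. On such a set the right side of the equation is
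Lipschitz, and it is bounded in $H^k$ by $C'\eps^{-3/2}$. Hence the solution exists
for $-\eps^{7/4}\le t\le0$, and
$$\|U(t)-U(0)\|_{H^k}\le C'\eps^{1/4}.$$

Put $g(t)=\Phi^N(U(t))$. For small $\eps$ we have
$\|g\|_{H^2_+}\le C\delta_0$, and so $|g|<R/2$. Let $\mathcal R_N(U)$ be the left
side of \eqref{inv} for $\Phi=\Phi^N$. Then $g$ solves \eqref{cut} with the
additional source
$$
z=-\eps^{-2}\mathcal R_N(U)+\eps^{-1}(\Phi^N)'(U)(I-\Lambda)P_0\Tr g .
$$
Lemma \ref{coef} gives $\|\mathcal R_N(U)\|_{H^2}\le C'\eps^{N+1}$. Moreover,
$P_0\Tr g$ is bounded in $H^{k-N-1}$, so that
$$\|(I-\Lambda)P_0\Tr g\|_{H^{N+2}}\le C'\eps^{(k-2N-3)/2}\le C'\eps^N .$$
Thus $|z|\le C'\eps^{N-1}$.

Fix $K_0$, independent of $\eps$ and $N$, such that the factor $Ce^{-cK_0}$ in
\eqref{att2} is at most $\frac12$. Let
$I=[t,t+K_0\eps^2]\subset[-\eps^{7/4},0]$. By \eqref{Dsim},
$\D(g)\le C\eps^{-2}\|g\|_{H^2_+}^2$. Hence $\gamma_I(g)\le C\sqrt{K_0}\,\delta_0$,
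which is at most $R$ if $\delta_0$ is small. Then \eqref{lin}, \eqref{lip} and
\eqref{aint} give
$$
|g(t+K_0\eps^2)-\Psi_{K_0\eps^2}g(t)|\le C\|z\|_{L^1(I;X)}\le C'\eps^{N+1}.
$$
By \eqref{att2}, the function $d(t)=\dist(g(t),\M)$ therefore satisfies
$$
d(t+K_0\eps^2)\le\tfrac12d(t)+C'\eps^{N+1},\qquad d(t)\le R .
$$
Iterating this inequality $\lfloor\eps^{-1/4}/K_0\rfloor$ times yields
$d(0)\le C'\eps^{N+1}$. Finally,
$$
|g(0)-\Phi^N(U_0)|\le C'\|(I-\Lambda)U_0\|_{H^{N+2}}\le C'\eps^{N+1}.
$$
This proves \eqref{goal}, and hence the theorem. \qed

\section{Appendix}\label{s5}

\subsection{The Chapman--Enskog coefficients}

Put $G_0(U)=U$. The $P_0$ component of \eqref{inv} holds identically. Its $P_1$
component is equivalent to the recursion
\begin{equation}\label{rec}
LG_{n+1}=P_1\Tr G_n-\sum_{i+j=n}\Gamma(G_i,G_j)
-\sum_{i+j=n,\ i\ge1}G_i'(U)P_0\Tr G_j .
\end{equation}
Let $\mathcal Z$ be the space of bounded functions of $v$ that decay faster than
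every power.

\begin{lem}\label{coef}
For $n\ge1$, $G_n(U)$ is a polynomial in the five components of $U$ and their
derivatives, with no constant term and with coefficients in
$\mathcal Z\cap N_0^\perp$. Each monomial contains at most $n$ derivatives in total.
Moreover, $\|\mathcal R_N(U)\|_{H^2}\le C'\eps^{N+1}$ on bounded subsets of
$H^{2N+3}$.
\end{lem}

\begin{proof}
The space $\mathcal Z$ is stable under $P_0$, $\Gamma$ and multiplication by $v$. By
Grad's estimates (see \cite{UY}), $L^{-1}$ maps $\mathcal Z\cap N_0^\perp$ into
itself. The right side of \eqref{rec} is orthogonal to $N_0$, so the first two
assertions follow by induction.

By \eqref{rec}, $\mathcal R_N$ is a polynomial in $\eps$ that is divisible by
$\eps^{N+1}$. Its monomials contain at most $2N+1$ derivatives. The last assertion
follows because $H^2_x$ is an algebra.
\end{proof}

\subsection{The variational principle}

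\begin{lem}[Ekeland \cite{Ek}]\label{Ek}
Let $\phi\ge0$ be a continuous function on a complete metric space $(Z,\rho)$. For
every parameter $\beta>0$ and starting point $z_0\in Z$, there is $z\in Z$ such that
$$
\phi(z)+\beta\rho(z,z_0)\le\phi(z_0),\qquad
\phi(z')\ge\phi(z)-\beta\rho(z,z')\quad\text{for all }z'\in Z .
$$
\end{lem}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for
solutions of differential equations in a Hilbert space, \emph{Comm. Pure Appl.
Math.} 20 (1967).

\bibitem{BU} C. Bardos and S. Ukai, The classical incompressible Navier--Stokes
limit of the Boltzmann equation, \emph{Math. Models Methods Appl. Sci.} 1 (1991).

\bibitem{Bo} A. V. Bobylev, The Chapman--Enskog and Grad methods for solving the
Boltzmann equation, \emph{Sov. Phys. Dokl.} 27 (1982).

\bibitem{Ca} R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann
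equation, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem{CGT} K. Carrapatoso, I. Gallagher and I. Tristani, The Navier--Stokes limit
of kinetic equations for low regularity data, arXiv:2503.12046.

\bibitem{CFKM} P. Constantin, C. Foias, I. Kukavica and A. Majda, Dirichlet
quotients and 2D periodic Navier--Stokes equations, \emph{J. Math. Pures Appl.} 76
(1997).

\bibitem{CFNT} P. Constantin, C. Foias, B. Nicolaenko and R. Temam, \emph{Integral
Manifolds and Inertial Manifolds for Dissipative Partial Differential Equations},
Springer, 1989.

\bibitem{Ek} I. Ekeland, On the variational principle, \emph{J. Math. Anal. Appl.}
47 (1974).

\bibitem{EP} R. Ellis and M. Pinsky, The first and second fluid approximations to
the linearized Boltzmann equation, \emph{J. Math. Pures Appl.} 54 (1975).

\bibitem{FS} C. Foias and J.-C. Saut, Asymptotic behavior, as $t\to+\infty$, of
solutions of Navier--Stokes equations and nonlinear spectral manifolds,
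\emph{Indiana Univ. Math. J.} 33 (1984).

\bibitem{FST} C. Foias, G. Sell and R. Temam, Inertial manifolds for nonlinear
evolutionary equations, \emph{J. Differential Equations} 73 (1988).

\bibitem{GT} I. Gallagher and I. Tristani, On the convergence of smooth solutions
from Boltzmann to Navier--Stokes, arXiv:1903.02214.

\bibitem{GL} P. Gervais and B. Lods, Hydrodynamic limits for kinetic equations
preserving mass, momentum and energy: a spectral and unified approach in the presence
of a spectral gap, \emph{Ann. H. Lebesgue} 7 (2024).

\bibitem{GK} A. N. Gorban and I. Karlin, Hilbert's 6th problem: exact and
approximate hydrodynamic manifolds for kinetic equations, \emph{Bull. Amer. Math.
Soc.} 51 (2014).

\bibitem{Gr} H. Grad, Asymptotic theory of the Boltzmann equation, \emph{Phys.
Fluids} 6 (1963).

\bibitem{GMM} M. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric
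operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{Guo} Y. Guo, Boltzmann diffusive limit beyond the Navier--Stokes
approximation, \emph{Comm. Pure Appl. Math.} 59 (2006).

\bibitem{H} D. Hilbert, Begr\"undung der kinetischen Gastheorie, \emph{Math. Ann.}
72 (1912).

\bibitem{Ko} F. Kogelbauer, Non-hydrodynamic solutions to the linear
density-dependent BGK equation, arXiv:2601.15259.

\bibitem{KK} F. Kogelbauer and I. Karlin, Rigorous hydrodynamics from linear
Boltzmann equations and viscosity-capillarity balance, \emph{Phys. Rev. E} 110
(2024).

\bibitem{LZ} Y. Li and M. Zhong, Incompressible Navier--Stokes limit of the
relativistic Boltzmann equation with the optimal convergence rate, arXiv:2609.22738.

\bibitem{LY} T.-P. Liu and S.-H. Yu, Invariant manifolds for steady Boltzmann flows
and applications, \emph{Arch. Ration. Mech. Anal.} 209 (2013).

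\bibitem{McK} H. P. McKean, A simple model of the derivation of fluid mechanics from
the Boltzmann equation, \emph{Bull. Amer. Math. Soc.} 75 (1969).

\bibitem{SR} L. Saint-Raymond, A mathematical PDE perspective on the Chapman--Enskog
expansion, \emph{Bull. Amer. Math. Soc.} 51 (2014).

\bibitem{UY} S. Ukai and T. Yang, \emph{Mathematical Theory of Boltzmann Equation},
Lecture Notes Series 8, Liu Bie Ju Centre, City University of Hong Kong, 2006.

\end{thebibliography}

\end{document}
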